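\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}

\title{The Erd\H{o}s--Gallai cycle decomposition with a small constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the 1960s, Erd\H{o}s and Gallai conjectured that the edges of a graph on $n$ vertices can be partitioned into $O(n)$ cycles and single edges. This was proved in 2026, with an unspecified constant. We show that $20n$ parts always suffice. For bipartite graphs, some of which need $(\frac32-o(1))n$ parts, we show that $2n-2$ suffice, and that $n-1$ cycles suffice when all degrees are even.
\end{abstract}

\section{Introduction}

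A \emph{decomposition} of a graph is a partition of its edge set. Erd\H{o}s and Gallai conjectured that every graph on $n$ vertices has a decomposition into $O(n)$ cycles and single edges (see~\cite{EGP}). Erd\H{o}s~\cite{Erdos} observed that some complete bipartite graphs need $(\frac32-o(1))n$ parts. A matching upper bound would follow from Haj\'os' conjecture (see~\cite{Lovasz}), which states that $\lfloor\frac{n-1}{2}\rfloor$ cycles suffice when all degrees are even.

Good constants are known for restricted classes: planar graphs~\cite{Seyffarth}, projective-planar graphs~\cite{FanXu}, graphs of maximum degree $4$~\cite{AABC}, and large graphs of linear minimum degree~\cite{GGKO}. For arbitrary graphs, Conlon, Fox and Sudakov~\cite{CFS} obtained $O(n\log\log n)$ parts, and Buci\'c and Montgomery~\cite{BM} obtained $O(n\log^* n)$. Recently, OpenAI~\cite{OpenAI} and Kim~\cite{Kim} proved the conjecture. Both theorems are stated with an unspecified constant, and we know of no numerical bound valid for all graphs, or even for all bipartite graphs.

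We give such a bound.

\begin{thm}\label{thm:main}
Every graph on $n$ vertices has a decomposition into at most $20n$ cycles and single edges. If all its degrees are even, it has a decomposition into at most $19n$ cycles.
\end{thm}

We come much closer to the truth for bipartite graphs, the class that contains Erd\H{o}s' examples.

\begin{thm}\label{thm:bip}
Every bipartite graph on $n\geq1$ vertices has a decomposition into at most $n-1$ cycles and one forest. In particular, $2n-2$ cycles and single edges suffice, and $n-1$ cycles suffice if all degrees are even.
\end{thm}

The optimal constant therefore lies between $\frac32$ and $20$ in general, and between $\frac32$ and $2$ for bipartite graphs. We do not determine it, and we do not prove Haj\'os' conjecture. Theorem~\ref{thm:bip} is within a factor $2$ of that conjecture.

Our plan is the one used by Blanch\'e, Bonamy and Bonichon~\cite{BBB} for path decompositions of planar graphs. They do not reduce a minimal counterexample one vertex at a time. They find a family of special vertices in a piece of the graph cut off by few vertices, link the family by paths that may run far away, and remove it all at once, so that its members share the cost of the new paths. Their families have two or four vertices. Ours make up a constant fraction of the piece. We show that a minimal counterexample avoids three configurations (Lemma~\ref{lem:mce}, in Sections~\ref{sec:mce} and~\ref{sec:ciii}), and then that every nonempty graph contains one of them (Lemma~\ref{lem:unavoidable}, in Section~\ref{sec:nomce}).

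The closest earlier argument is Kim's~\cite{Kim}. It introduced a bounded potential of the degrees, and the alternative between removing a cycle that lowers this potential and eliminating the vertices of a dense piece. We use both. Our piece comes from P\'osa rotations, as in work on separating systems~\cite{BBDNS,BN}, and closing the paths of Lov\'asz' theorem into cycles is an idea of~\cite{CFS,BM}. The small constant comes from Theorem~\ref{thm:bip}, which handles all edges leaving the special vertices at once, and from a way of closing paths that needs no expanders.

\section{Preliminaries}

Graphs are finite and simple. We write $d(v)$ for the degree of $v$, and $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$. A \emph{closed trail} is a closed walk with no repeated edge, considered up to its starting point. We use three classical results.

\begin{lem}\label{lem:lovasz}
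Every graph has a decomposition into paths such that each vertex is an end of at most two of them.
\end{lem}

\begin{proof}
Attach a new leaf to each vertex of even degree. The resulting graph has $n'$ vertices, all of odd degree. By Lov\'asz' theorem~\cite{Lovasz}, it has a decomposition into at most $n'/2$ paths and cycles. Every vertex is an end of some path, so there is no cycle and every vertex is an end of exactly one path. Now delete the new leaves, and discard the paths left without edges.
\end{proof}

\begin{lem}\label{lem:greedy}
Let $\beta\geq1$ and $\alpha\geq 9\beta$. A graph with $n\geq1$ vertices and at most $\alpha n$ edges has at most $\frac n2\ln\frac\alpha\beta$ edge-disjoint cycles whose removal leaves fewer than $\beta n$ edges.
\end{lem}

\begin{proof}
By a theorem of Erd\H{o}s and Gallai~\cite{EG}, a graph with $n$ vertices and $e\geq n$ edges has a cycle of length at least $2e/(n-1)$. Remove such cycles as long as at least $\beta n$ edges remain. Each removal multiplies the number of edges by at most $\exp(-\frac{2}{n-1})$. The number of removals is thus at most $1+\frac{n-1}{2}\ln\frac\alpha\beta$, which is enough since $\ln\frac\alpha\beta\geq2$.
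\end{proof}

\begin{lem}[\cite{Posa,BBDK}]\label{lem:posa}
Every nonempty graph of minimum degree at least $2$ has a nonempty set $S$ of vertices such that $|N(S)|\leq2|S|$ and some cycle contains $S$.
\end{lem}

\begin{proof}
Let $P$ be a longest path, with first vertex $v$. If $Q=v\dots xx'\dots y$ is a path and $xy$ is an edge not on $Q$, a \emph{rotation} turns $Q$ into $v\dots xy\dots x'$. Let $S$ be the set of last vertices of the paths obtained from $P$ by zero or more rotations. P\'osa's lemma states that $|N(S)|\leq 2|S|$.

Let $x$ be the first vertex of $P$ with a neighbor in $S$, and let $y\in S$ be such a neighbor. By induction, every path obtained by rotations starts with the section of $P$ from $v$ to $x$. Choose one that ends at $y$. Its section from $x$ to $y$ contains $S$ and all neighbors of $y$. It therefore has at least three vertices, and forms a cycle with the edge $xy$.
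\end{proof}

We also use Hoeffding's inequality: a sum of $s$ independent variables with values in $\{0,1\}$ exceeds its mean by $\lambda s$ or more with probability at most $\exp(-2\lambda^2s)$, and the same holds for the lower tail.

\section{Bipartite graphs}\label{sec:bip}

The idea is to give each vertex at most one token, and to show that every cycle needs two tokens whereas creating a cycle produces at most one. Starting from monotone trails is reminiscent of Graham and Kleitman's argument on increasing paths~\cite{GK}.

Fix a linear order on the vertices. A \emph{passage} of an oriented closed trail is a triple $(x,v,y)$ of consecutive vertices. It is a \emph{descent} if $x>y$.

\begin{claim}\label{cl:start}
A graph on $n$ vertices with all degrees even has a decomposition into oriented closed trails with at most $n$ descents in total.
\end{claim}

\begin{proof}
Let $x_1<\dots<x_{2r}$ be the neighbors of a vertex $v$. Call $\{vx_{2i-1},vx_{2i}\}$ the $i$-th \emph{pair} at $v$. Following the pairs from edge to edge splits the graph into closed trails. Orient each of them. Every pair now consists of one entering edge and one leaving edge.

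Keep this orientation, but form new trails. At $v$, let the entering edge of the $i$-th pair be followed by the leaving edge of the $(i+1)$-th pair, with indices taken modulo $r$. This defines a permutation of the edges, whose orbits are oriented closed trails. Only the passage with $i=r$ can be a descent at $v$.
\end{proof}

\begin{claim}\label{cl:split}
An oriented closed trail that visits some vertex twice can be split into two oriented closed trails, with at most one more descent in total.
\end{claim}

\begin{proof}
Replace two passages $(x,v,y)$ and $(x',v,y')$ with $(x,v,y')$ and $(x',v,y)$. This splits the trail in two. To gain two descents, both old passages would have to be non-descents and both new ones descents. This means $x\leq y<x'\leq y'<x$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Removing a maximal family of edge-disjoint cycles leaves a forest, and the removed edges form a graph with all degrees even. We may thus assume that all degrees are even and that there is at least one edge.

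Start with the $w\geq1$ trails of Claim~\ref{cl:start}, and apply Claim~\ref{cl:split} until every trail is a cycle. If we end with $c$ cycles, we have split $c-w$ times, so there are at most $n+c-w$ descents.

Each cycle has the form $a_1b_1\dots a_\ell b_\ell$ with $\ell\geq2$. The cyclic sequence $a_1,\dots,a_\ell$ decreases somewhere, which gives a descent at some $b_i$. Likewise, there is a descent at some $a_j$. Hence $2c\leq n+c-w$, and $c\leq n-1$.
\end{proof}

\section{Properties of a minimal counterexample}\label{sec:mce}

Let $D=2.1\cdot10^{13}$. The size of $D$ is harmless, as only its logarithm enters the final bound. Define
\[
\varphi(x)=\begin{cases}0&\text{if }x\leq D,\\ 2-2(D/x)^{1/4}&\text{if }x\geq D,\end{cases}
\qquad\omega(x)=D^{1/4}x^{-5/4},\qquad \Phi(G)=\sum_{v\in V(G)}\varphi(d(v)).
\]
We have $\Phi(G)\leq2|V(G)|$, and $\Phi$ does not increase when passing to a subgraph. The derivative of $\varphi$ at $x>D$ is $\omega(x)/2$, which is decreasing. Therefore
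\begin{equation}\label{eq:drop}
\varphi(x)-\varphi(x-2)\geq\omega(x)\qquad\text{for }x\geq D+2.
\end{equation}

\begin{defn}
A \emph{good packing} of a graph $G$ consists of a partition of $V(G)$ into two possibly empty sets $X$ and $Y$, and a decomposition of $G$ into:
\begin{itemize}
\item at most $\Phi(G)+13|Y|$ cycles;
\item a set $R_X$ of at most $(D+1)|X|$ edges, each with an end in $X$;
\item a set $R_Y$ of at most $24|Y|$ edges.
\end{itemize}
\end{defn}

We will show that every graph has a good packing, and deduce Theorem~\ref{thm:main}. A \emph{minimal counterexample} is a graph $G$ with no good packing for which $|V(G)|+|E(G)|$ is minimum. Such a graph is nonempty.

\begin{lem}\label{lem:mce}
A minimal counterexample contains none of the following configurations:
\begin{itemize}
\item $(C_I)$: a vertex of degree at most $D+1$;
\item $(C_{II})$: a cycle $C$ with $\sum_{v\in V(C)}\omega(d(v))\geq1$;
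\item $(C_{III})$: two sets of vertices $A\subseteq T$, with $t=|T|$, and a real $k\geq7$, such that $t\geq10^9k^5$, $|A|\geq t/4$, and every vertex of $A$ has at least $t/k$ neighbors, all in $T$.
\end{itemize}
\end{lem}

The third configuration is reduced by the following lemma, which we prove in Section~\ref{sec:ciii}.

\begin{lem}\label{lem:ciii}
If a graph contains $(C_{III})$, then it has a nonempty set $U$ of vertices and at most $13|U|$ edge-disjoint cycles that cover all but at most $24|U|$ of the edges with an end in $U$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:mce}]
Let $G$ be a minimal counterexample. In each case we extend a good packing of a proper subgraph to $G$, a contradiction.

If $v$ is as in $(C_I)$, take a good packing of $G-v$. Add $v$ to $X$, and its edges to $R_X$. So from now on all degrees are at least $D+2$.

If $C$ is as in $(C_{II})$, then $\Phi(G-E(C))\leq\Phi(G)-1$ by~\eqref{eq:drop}. Add $C$ to a good packing of $G-E(C)$.

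If $G$ contains $(C_{III})$, delete the set $U$ and the edges of the cycles given by Lemma~\ref{lem:ciii}, and take a good packing of what remains. Add these cycles to it, add $U$ to $Y$, and add the uncovered edges with an end in $U$ to $R_Y$.
\end{proof}

\section{Configuration $(C_{III})$}\label{sec:ciii}

This section proves Lemma~\ref{lem:ciii}. Fix $A$, $T$, $t$ and $k$ as in $(C_{III})$. We work in the subgraph $F$ induced by $T$, which contains every edge with an end in $A$. Let
\[
\mu=\frac{t}{25k^2},\qquad\text{so that}\qquad \mu\geq4\cdot10^7k^3\quad\text{and}\quad\mu\geq100\,t^{3/5}.
\]

The set $U$ of \emph{special vertices} will be a subset of $A$. Theorem~\ref{thm:bip} takes care of the edges leaving $U$, so the difficulty lies in the edges inside $U$. We decompose these into paths, and close each path through $T\setminus U$. To do so, we split most of $A$ into a few classes within which linking is easy. When a path moves from one class to another, we move back along a spare edge between the same two classes.

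\subsection{Classes}

Two vertices of $A$, possibly equal, are \emph{close} if they have at least $\mu$ common neighbors. The next claim is proved by dependent random choice (see~\cite{FS}).

\begin{claim}\label{cl:classes}
There are $m\leq5k$ disjoint sets $K_1,\dots,K_m\subseteq A$, called \emph{classes}, that cover at least $0.9|A|$ vertices and have the following property. For any two vertices $x,y$ of the same class, at least $\mu$ vertices of $A$ are close to both $x$ and $y$.
\end{claim}

\begin{proof}
We choose the classes one at a time. Let $A'$ be the set of vertices of $A$ that are not yet in a class, and assume $|A'|>|A|/10\geq t/40$.

Pick a vertex of $T$ uniformly at random, and let $Z$ be the set of its neighbors in $A'$. Let $b$ be the number of ordered pairs of vertices of $Z$ that are not close. Then $\mathbb E|Z|\geq|A'|/k$ and $\mathbb E\,b\leq|A'|^2\mu/t$, so
\[
\mathbb E\bigl(|Z|^2-8b\bigr)\geq\frac{17}{25}\cdot\frac{|A'|^2}{k^2}.
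\]
We may thus fix $Z$ with $|Z|\geq0.82|A'|/k$ and $b\leq|Z|^2/8$.

The new class $K$ consists of the vertices of $Z$ that are close to more than $\frac23|Z|$ vertices of $Z$. We have $|Z\setminus K|\leq\frac38|Z|$, hence $|K|\geq|A'|/(2k)$. For $x,y\in K$, the number of vertices close to both is at least $|Z|/3\geq t/(147k)\geq\mu$, as $k\geq7$.

Each class takes a fraction at least $1/(2k)$ of $A'$. So we stop after at most $1+2k\ln10\leq5k$ classes.
\end{proof}

\subsection{Special vertices and spare edges}

Let $\Delta=\lfloor t/(3000k^3)\rfloor$. Then $\Delta\geq t/(3100k^3)$ and $m\Delta\leq\mu/24$. There are at most $12.5k^2$ pairs of classes.

For $i<j$, let $B_{ij}$ be a set of edges between $K_i$ and $K_j$ that is maximal by inclusion subject to two conditions: it has at most $10t$ edges, and at most $\Delta$ of them at each vertex. It is \emph{full} if it has exactly $10t$ edges. A vertex is \emph{saturated} if it lies on $\Delta$ edges of some $B_{ij}$. If $B_{ij}$ is not full, then every edge between $K_i$ and $K_j$ that is not in $B_{ij}$ has a saturated end. The number of saturated vertices is at most
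\[
12.5k^2\cdot\frac{20t}{\Delta}\leq7.75\cdot10^5k^5\leq\frac{t}{1000}.
\]

Given a set $U^*\subseteq K_1\cup\dots\cup K_m$, call an edge of $B_{ij}$ \emph{spare} if it has no end in $U^*$. Let $z_{ij}$ be the number of spare edges of $B_{ij}$, minus the number of edges of $B_{ij}$ with both ends in $U^*$.

\begin{claim}\label{cl:random}
The set $U^*$ can be chosen so that:
\begin{enumerate}
\item[(a)] $|U^*|\geq0.087t$;
\item[(b)] any two close vertices have at least $\mu/2$ common neighbors outside $U^*$;
\item[(c)] for any two vertices of the same class, at least $\mu/2$ vertices outside $U^*$ are close to both;
\item[(d)] $z_{ij}\geq t$ whenever $B_{ij}$ is full;
\item[(e)] $\sum_{i<j}\max(-z_{ij},0)\leq t$.
\end{enumerate}
\end{claim}

\begin{proof}
Put each vertex of each class in $U^*$ independently with probability $\frac25$.

The classes cover at least $0.225t$ vertices. By Hoeffding's inequality with $\lambda=0.01$, (a) fails with probability at most $\exp(-4\cdot10^{-5}t)$. Items (b) and (c) concern at most $2t^2$ sets, each of size at least $\mu$. With $\lambda=0.1$, one of them fails with probability at most $2t^2\exp(-\mu/50)\leq2t^2\exp(-2t^{3/5})$. As $t>10^{13}$, both bounds are below $\frac1{100}$.

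Let $d_{ij}(v)$ be the number of edges of $B_{ij}$ at $v$. Then $z_{ij}=|B_{ij}|-\sum_{v\in U^*}d_{ij}(v)$, so
\[
\mathbb E\,z_{ij}=\frac{|B_{ij}|}{5},\qquad \operatorname{Var}z_{ij}=\frac6{25}\sum_vd_{ij}(v)^2\leq\frac{\Delta|B_{ij}|}{2}.
\]
If $B_{ij}$ is full, Chebyshev's inequality gives $\Pr(z_{ij}<t)\leq5\Delta/t$. So (d) fails with probability at most $62.5k^2\Delta/t<\frac1{100}$.

Finally, $\max(-z,0)\leq(z-a)^2/(4a)$ for all real $z$ and all $a>0$. Taking $a=\mathbb E\,z_{ij}$ when $B_{ij}$ is nonempty gives $\mathbb E\max(-z_{ij},0)\leq\Delta$. By Markov's inequality, (e) fails with probability at most $12.5k^2\Delta/t<\frac1{100}$.
\end{proof}

Fix such a set $U^*$, and let $U$ be the set of its unsaturated vertices. Then $|U|\geq0.086t\geq t/12$.

If $B_{ij}$ is not full, it contains every edge of $F[U]$ between $K_i$ and $K_j$. We \emph{discard} as few of these edges as possible, so that the number remaining is at most the number of spare edges of $B_{ij}$. This discards at most $\max(-z_{ij},0)$ edges, hence at most $t$ in total by (e). Let $H$ be $F[U]$ without the discarded edges. Together with (d), we obtain the following for all $i<j$:
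\begin{equation}\label{eq:supply}
\text{$B_{ij}$ has at least $\min(t,h_{ij})$ spare edges,}
\end{equation}
where $h_{ij}$ is the number of edges of $H$ between $K_i$ and $K_j$.

\subsection{Closing the paths}

Decompose $H$ into paths by Lemma~\ref{lem:lovasz}. There are at most $|U|$ of them.

\begin{claim}\label{cl:close}
These paths extend to pairwise edge-disjoint cycles of $F$, one for each path, such that no added edge has both ends in $U$.
\end{claim}

\begin{proof}
Let $P$ be one of the paths, with ends $x$ and $y$. The classes met along $P$ form a walk from the class of $x$ to the class of $y$. Extract from it a sequence of distinct classes $L_0,\dots,L_r$, possibly with $r=0$, such that $x\in L_0$, $y\in L_r$, and $P$ has an edge between $L_{s-1}$ and $L_s$ for each $1\leq s\leq r$.

For each such $s$, \emph{assign} to $P$ a spare edge $b_{s-1}a_s$ with $b_{s-1}\in L_{s-1}$ and $a_s\in L_s$. At most $\min(t,h_{ij})$ paths need an edge between $K_i$ and $K_j$. By~\eqref{eq:supply}, we can therefore take all assigned edges to be distinct. Let $a_0=x$ and $b_r=y$, and call the vertices $a_s$ and $b_s$ the \emph{terminals} of $P$. Apart from $x$ and $y$, they lie outside $U$.

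It remains to join $a_s$ to $b_s$ whenever they differ. We use a \emph{connector}, that is, a path $a_s\,w\,v\,w'\,b_s$ with $w,v,w'\notin U^*$. We choose the connectors one at a time. An edge is \emph{used} if it is assigned to some path or belongs to a connector already chosen. A vertex is \emph{busy} if it lies on at least $\mu/12$ used edges. Each new connector must consist of unused edges. Its inner vertices must not be busy, must not be terminals of $P$, and must not lie on an earlier connector for $P$.

We first bound the obstacles that these rules create. A vertex lies on at most $m\Delta\leq\mu/24$ assigned edges. It is an end of at most $\max(m\Delta,2)\leq\mu/24$ connectors. It receives at most $\mu/12+2$ edges as an inner vertex of connectors. So it always lies on at most $\mu/6+2$ used edges.

Each path accounts for at most $5m$ used edges, so there are at most $25kt$ in total. Hence at most $50kt/(\mu/12)=15000k^3$ vertices are busy. The terminals and connectors of $P$ have at most $5m$ vertices. Altogether, fewer than $\mu/100$ vertices are forbidden as inner vertices at any time.

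By Claim~\ref{cl:random}(c), we can now choose an allowed vertex $v\notin U^*$ that is close to both $a_s$ and $b_s$. By Claim~\ref{cl:random}(b), $a_s$ and $v$ have at least $\mu/2$ common neighbors outside $U^*$. At most $\mu/3+4$ of them are joined to $a_s$ or $v$ by a used edge, so we can choose an allowed vertex $w$ among the others. We choose $w'\neq w$ for $v$ and $b_s$ in the same way.

The assigned edges and the connectors of $P$ form a path from $x$ to $y$, of length at least $4$, whose inner vertices lie outside $U$. Since $P$ lies inside $U$, their union is a cycle. The cycles obtained in this way are edge-disjoint by construction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ciii}]
The at most $|U|$ cycles of Claim~\ref{cl:close} cover all edges inside $U$, except the at most $t$ discarded ones. The edges between $U$ and $T\setminus U$ that they do not cover form a bipartite graph on $t$ vertices. By Theorem~\ref{thm:bip}, at most $t$ further cycles cover all but at most $t$ of its edges. No other edge has an end in $U$. We have used at most $t+|U|\leq13|U|$ cycles, and left at most $2t\leq24|U|$ of the edges with an end in $U$ uncovered.
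\end{proof}

\section{No minimal counterexample exists}\label{sec:nomce}

The last ingredient is that the three configurations cannot all be avoided. P\'osa's lemma plays here the role that Euler's formula plays for planar graphs.

\begin{lem}\label{lem:unavoidable}
Every nonempty graph contains $(C_I)$, $(C_{II})$ or $(C_{III})$.
\end{lem}

\begin{proof}
Assume that the graph contains neither $(C_I)$ nor $(C_{II})$. Take $S$ as in Lemma~\ref{lem:posa}, and let $T=S\cup N(S)$ and $t=|T|$. Then $D<t\leq3|S|$.

As $S$ lies on a cycle, we have $\sum_{v\in S}\omega(d(v))<1$. So the set $A$ of vertices $v\in S$ with $\omega(d(v))<4/|S|$ has at least $\frac34|S|\geq t/4$ elements. All neighbors of $A$ are in $T$.

Let $k=12^{4/5}(t/D)^{1/5}$. Then $k\geq12^{4/5}>7$ and $t=Dk^5/12^4\geq10^9k^5$. Each $v\in A$ satisfies $D^{1/4}d(v)^{-5/4}<12/t$, that is, $d(v)>t/k$. This is configuration $(C_{III})$.
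\end{proof}

By Lemmas~\ref{lem:mce} and~\ref{lem:unavoidable}, every graph has a good packing. It remains to decompose the edges that such a packing leaves over.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ have $n\geq1$ vertices, and take a good packing of $G$. It has at most $2n+13|Y|$ cycles. We remove more cycles in three steps.
\begin{enumerate}
\item If $X$ is nonempty, apply Lemma~\ref{lem:greedy} to the edges of $R_X$ inside $X$, with $\alpha=D+1$ and $\beta=24$. As $\frac12\ln\frac{D+1}{24}<14$, this removes at most $14|X|$ cycles, and it leaves at most $24|X|$ edges.
\item The other edges of $R_X$ join $X$ to $Y$. By Theorem~\ref{thm:bip}, we can remove at most $n$ cycles from them and leave at most $n$ edges.
\item Counting $R_Y$, at most $24|X|+n+24|Y|=25n$ edges remain. By Lemma~\ref{lem:greedy} with $\alpha=25$ and $\beta=1$, we can remove at most $\frac n2\ln25<1.61n$ cycles and leave fewer than $n$ edges.
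\end{enumerate}
In total, we have removed at most
\[
2n+13|Y|+14|X|+n+1.61n\leq18.61n
\]
cycles, and fewer than $n$ edges remain. This gives at most $20n$ parts.

If all degrees of $G$ are even, then so are all degrees of the remaining graph. It therefore has a decomposition into fewer than $n/3$ cycles, which gives at most $19n$ cycles in all.
\end{proof}

\end{document}
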